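\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ic}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\qq}{\mathsf q}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Quantum KdV Hamiltonians of Minimal Models]
{Quantum KdV Hamiltonians of Virasoro Minimal Models Have Simple Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the local quantum KdV Hamiltonians are diagonalizable, with real
and simple joint spectrum, on the direct sum of the irreducible modules of any
Virasoro minimal model, unitary or not. The same holds for the unitary modules
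of central charge $1$. The main step is to show that, on every level, the
Laplacian of the Felder complex is a polynomial in the Hamiltonians. It follows
that no joint eigenvalue on these modules is shared by a null vector of the
corresponding Verma module.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quantum KdV Hamiltonians}
Let $L(c,h)$ be the irreducible module over the Virasoro algebra with central
charge $c$ and highest weight $h$. The operators
\[
I_1=L_0-\frac c{24}\,,\qquad
I_3=2\sum_{n>0}L_{-n}L_n+L_0^2-\frac{c+2}{12}\,L_0+\frac{c\,(5c+22)}{2880}
\]
are the first members of a sequence $I_1,I_3,I_5,\dots$ of commuting operators
on $L(c,h)$. They are called the quantum KdV Hamiltonians, or the local
integrals of motion of conformal field theory, see \cite{FFr1}, \cite{BLZ1}.
The eigenspaces of $I_1$ are large. The problem is to decide whether the whole
sequence removes this degeneracy. We say that the Hamiltonians have
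{\it simple spectrum\/} on a module if they are simultaneously diagonalizable
and all joint eigenspaces are one-dimensional.

The joint eigenvalues are the subject of the ODE/IM correspondence, which
relates them to Schr\"odinger operators, see \cite{BLZ4}, \cite{FFr2}. On the
multiplicities, the following is known. Wang, Wang and Zhang \cite{WWZ} showed
that $I_1$ and $I_3$ separate all states if $(c,h)$ lies outside a countable
union of curves. For $c=-2$ the Hamiltonians are bilinear in free fermions
\cite{DMS}, and their action on Fock and Verma modules is studied in \cite{MR},
\cite{Zho}. The Ising model, $c=1/2$, is also described by a free fermion.

The minimal models correspond to a countable set of points $(c,h)$, so a
statement about generic parameters does not apply to them. In the Lee--Yang
model, for instance, $I_3$ is the zero operator \cite{DM}. It has been
conjectured for certain minimal models that the full sequence of Hamiltonians
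nevertheless separates the states. This conjecture is recorded as open in
\cite[Section 3.2]{WWZ}.

\smallskip
In this paper we prove the conjecture for all minimal models. Let $P,P'\ge2$ be
coprime integers and
\begin{equation}\label{kac}
c=1-\frac{6(P-P')^2}{PP'}\,,\qquad
h_{r,s}=\frac{(rP'-sP)^2-(P-P')^2}{4PP'}\,,
\end{equation}
where $1\le r<P$ and $1\le s<P'$. The set of the numbers $h_{r,s}$ is called the
Kac table. We show that {\it the Hamiltonians have real and simple spectrum on
the direct sum of the modules $L(c,h)$ with $h$ in the Kac table}, see
Theorem~\ref{main}. The model need not be unitary. We prove the same for the
modules $L(1,h)$, $h\ge0$, see Theorem~\ref{c=1}. Together these results cover
all unitary highest weight modules with $c\le1$.

\smallskip
The difficulty comes from the null vectors. A joint eigenvalue on $L(c,h)$ may
also occur on the maximal proper submodule of the Verma module $M(c,h)$, and
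then an eigenvector in $L(c,h)$ need not lift to an eigenvector in $M(c,h)$.
Here is an example.

Let $h=0$, $c\ne0$, and let $K=\sum_{n>0}L_{-n}L_n$. Level $3$ of $L(c,0)$ is
one-dimensional, and $K$ acts on it by $4+2c$. The null vectors of level $3$
form a two-dimensional space, on which $K$ has the characteristic polynomial
$(x-4-c/2)(x-6)-18$. At $x=4+2c$ this polynomial equals $3(c-3)(c+2)$. So the
two spectra meet for $c=3$ and $c=-2$.

Such collisions can destroy simplicity. The irreducible module $L(-2,-1/8)$ has
joint eigenspaces of arbitrarily large dimension, see Section~\ref{c=-2}. We
prove that in a minimal model there are no collisions on any level.

\subsection{Content of the paper}
In Section~\ref{sec vir} we define the algebra $\Ac$ generated by the
Hamiltonians. In Section~\ref{sec whit} we show that the Whittaker functional
generates the dual of each level of a Verma module over $\Ac$. This auxiliary
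statement is an analogue of a theorem of Kostant \cite{K}. The functional is
the one introduced in conformal field theory by Gaiotto \cite{G}.

In Section~\ref{sec fock} we consider Fock modules, which depend on two
parameters $\beta,p$. For real parameters the Hamiltonians are Hermitian with
respect to the positive definite free boson form, cf.~\cite{KL}. Our first main
result, Theorem~\ref{first}, says that an operator which commutes with the
Hamiltonians and depends holomorphically on {\it both\/} parameters is a
polynomial in the Hamiltonians at every point, including the resonant ones.

Sections \ref{sec int} and \ref{sec bax} concern the screening operators
$S_{r,s}$. The operator $S_{r,s}^\dag S_{r,s}$ is defined only on a curve in
the $(\beta,p)$-plane. We extend it to a neighborhood of the curve, away from an
explicit discrete set, by means of the nonlocal integrals of motion and the
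Baxter equation. These two tools are due to Bazhanov, Lukyanov and
Zamolodchikov \cite{BLZ1}, \cite{BLZ2}, \cite{BLZ3}. We need them outside the
domain of convergence of the integrals, and we prove the properties that we
use. The conclusion, Theorem~\ref{second}, is that $S_{r,s}^\dag S_{r,s}$ is a
polynomial in the Hamiltonians.

In Section~\ref{sec min} we realize a module of a minimal model as the kernel of
the Laplacian of the Felder complex \cite{F}. By Theorem~\ref{second}, the
eigenvalues of the Hamiltonians determine whether an eigenvector lies in this
kernel. This excludes collisions. The last step, from a cyclic vector and a
Hermitian form to simple spectrum, is the argument used in \cite{MTV} for the
Heisenberg chain and in \cite{FFR} for shift of argument algebras.
Section~\ref{sec other} treats $c=1$ and $c=-2$.

\section{Virasoro modules and algebra $\Ac$}\label{sec vir}

\subsection{Virasoro algebra}
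For $c\in\C$, let $U$ be the associative algebra with generators $L_n$,
$n\in\Z$, and relations
\[
[L_m,L_n]=(m-n)L_{m+n}+\frac c{12}(m^3-m)\,\delta_{m+n,0}\,.
\]
Verma modules, their quotients and Fock modules are graded by level,
$V=\bigoplus_{N\ge0}V[N]$, and $L_n$ lowers the level by $n$. Denote by $v_h$
the highest weight vector of $M(c,h)$.

\subsubsection{}\label{sing}
{\bf Theorem} \cite{FFu}, \cite{A}, \cite[Chapter 5]{IK}.
{\it For any $c,h$, a nonzero singular vector in $M(c,h)[N]$ has a nonzero
coefficient of $L_{-1}^Nv_h$ in the Poincar\'e--Birkhoff--Witt basis.}

\subsection{Fields on the cylinder}
Let $\Vc_c$ be the universal Virasoro vertex algebra, with generator $T$ of
weight $2$ and translation operator $\partial$. We write $T^k$ for
$(T_{(-1)})^k$ applied to the vacuum. An element of $\Vc_c$ has {\it length\/}
at most $k$ if it is a linear combination of monomials in at most $k$ modes of
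$T$ applied to the vacuum. The associated graded algebra of this filtration is
the algebra of differential polynomials $\C[T,T',T'',\dots]$.

An element $v\in\Vc_c$ acts on our modules by a field $v(u)$ on the cylinder,
which is a formal series in $e^{\pm u}$, see \cite{Zhu}. We have
$T(u)=\sum_nL_ne^{-nu}-c/24$. The matrix elements of $T(u')v(u)$ and of
$v(u)T(u')$ are expansions of the same rational function of $e^u,e^{u'}$, and
near $u'=u$ we have
\begin{equation}\label{ope}
T(u')\,v(u)=\sum_{j\in\Z}\,(T_{(j)}v)(u)\,(u'-u)^{-j-1}.
\end{equation}
Denote by $\oint v$ the constant term of $v(u)$. Then $\oint\partial v=0$ and
$[\oint v,\oint v']=\oint v_{(0)}v'$.

A monomial $L_{n_1}\cdots L_{n_j}$ is called normally ordered if its factors
with negative indices stand to the left of the other factors.

\subsubsection{}\label{modes}
{\bf Lemma.}
{\it\begin{enumerate}
\item[(i)] Let $v-T^k$ have length less than $k$. Then
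\[
\oint v=\sum_{n_1+\dots+n_k=0}:\!L_{n_1}\cdots L_{n_k}\!:\;+\;\cdots,
\]
where the dots denote a possibly infinite linear combination of normally ordered
monomials with fewer than $k$ factors and zero sum of indices.
\item[(ii)] Let two modules be paired so that
$\langle L_nx,y\rangle=\langle x,L_{-n}y\rangle$ for all $n$. If $v$ has even
weight, then $\langle(\oint v)x,y\rangle=\langle x,(\oint v)y\rangle$.
\end{enumerate}}

\begin{proof}
By \eqref{ope}, $[L_n,v(u)]=e^{nu}\sum_{j\ge0}\frac{n^j}{j!}(T_{(j)}v)(u)$. Move
the modes $L_n$, $n\ge0$, to the right in \eqref{ope}. We see that, for
$m\ge0$, the field $(T_{(-m-1)}v)(u)$ equals
$\frac1{m!}:\!\partial_u^mT(u)\,v(u)\!:$ plus a linear combination with constant
coefficients of the fields $(T_{(j)}v)(u)$, $j\ge0$. The operators $T_{(j)}$,
$j\ge0$, do not increase the length. Part (i) follows by induction on the length.

For $v$ of weight $d$ we have
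$\langle v(u)x,y\rangle=(-1)^d\langle x,v(-u)y\rangle$. Indeed, this is true for
the vacuum, and it passes from $v$ to $T_{(-m-1)}v$ by comparison of the
coefficients of $(u'-u)^m$ in \eqref{ope}. This gives (ii).
\end{proof}

\subsection{Hamiltonians}
Let $\Hc$ be the Heisenberg vertex algebra with generator $a$, where
$a_{(1)}a$ is the vacuum. For $\beta\in\C^\times$, set
\begin{equation}\label{param}
t=\frac{\beta^2}2\,,\qquad \rho=\frac\beta2-\frac1\beta\,,\qquad
c=1-12\rho^2=13-6t-\frac6t\,.
\end{equation}
There is a homomorphism $\iota_\rho:\Vc_c\to\Hc$,
$T\mapsto\frac12a_{(-1)}a+\rho\,\partial a$.

\subsubsection{}\label{FF}
{\bf Theorem} \cite[Section 4.7]{FFr1}.
{\it Let $\beta$ be generic. For every $k\ge1$, the classes of weight $2k$ in
$\Hc/\partial\Hc$ which commute with both sine-Gordon screening charges
$\oint e^{\pm\beta\varphi}$, where $\partial\varphi=a$, form a line. These lines
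are the images under $\iota_\rho$ of pairwise commuting lines in the Lie algebra
$\Vc_c/\partial\Vc_c$.}

\medskip
We need a normalization which is valid for all $c$. Polynomiality and
uniqueness in the next lemma are also proved in \cite{Zha}.

\subsubsection{}\label{Jk}
{\bf Lemma.}
{\it There exist elements $J_k\in\Vc_c$ of weight $2k$, $k\ge1$, whose
coefficients are real polynomials in $c$, such that $J_k-T^k$ has length less
than $k$ and the classes of the $J_k$ in $\Vc_c/\partial\Vc_c$ commute. These
classes are unique, and
$\iota_\rho(J_k)\equiv\iota_{-\rho}(J_k)$ modulo $\partial\Hc$.}

\begin{proof}
Let $c$ be arbitrary. Suppose that a nonzero class of weight $2k$ commutes with
the class of $T^2$. Choose a representative of minimal length $d$. Its symbol is
a differential polynomial of degree $d$ which is not a total derivative. On
symbols, $(T^2)_{(0)}$ acts as $6X$, where $X$ is the derivation commuting with
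$\partial$ such that $X(T)=TT'$. Hence $X$ maps the symbol to a total derivative.
Therefore the variational derivative $f\ne0$ of the symbol satisfies
$(X-T\partial)f=0$. We have
\[
X-T\partial=T'\Bigl(T'\frac{\partial}{\partial T'}+
\sum_{n\ge2}(n+1)\,T^{(n)}\frac{\partial}{\partial T^{(n)}}\Bigr)+\cdots,
\]
where the omitted terms do not increase the degree in $T'$. So the part of $f$
of top degree in $T'$ depends only on $T$. Thus $f$ is a multiple of $T^{d-1}$,
and comparison of weights gives $d=k$.

In weight $2k$, the classes of length less than $k$ form a hyperplane. We have
shown that the bracket with $T^2$ is injective on this hyperplane for every $c$.
The class of $T^2$ spans the component of weight $4$. By Theorem~\ref{FF}, the
linear system for the class of $J_k$ is solvable for generic $c$. Its matrix has
full column rank for all $c$. So the solution is unique, and it is a real
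rational function of $c$ without poles.

The automorphism $a\mapsto-a$ of $\Hc$ interchanges $\iota_\rho$ and
$\iota_{-\rho}$ and preserves each line of Theorem~\ref{FF}. It acts on this
line trivially, since the coefficient of $a^{2k}$ in $\iota_\rho(J_k)$ is
$2^{-k}\ne0$ and total derivatives do not contain $a^{2k}$. This proves the last
statement for generic $\beta$. That statement and commutativity are polynomial
identities, so they hold for all values of the parameters.
\end{proof}

The {\it quantum KdV Hamiltonians\/} are the operators $I_{2k-1}=\oint J_k$.
They define a level preserving action of the polynomial algebra
$\Ac=\C[I_1,I_3,I_5,\dots]$, which commutes with homomorphisms of Virasoro
modules. For a character $\chi$ of $\Ac$, denote by $V^\chi$ the
{\it generalized\/} eigenspace of a module $V$. We say that $\chi$ occurs in $V$
if $V^\chi\ne0$. Since $I_1=L_0-c/24$, the space $V^\chi$ lies in one level.

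\section{Whittaker functional}\label{sec whit}

A linear functional $w$ on a Virasoro module is called a {\it Whittaker
functional\/} if $wL_{-1}=w$ and $wL_{-n}=0$ for $n\ge2$.

\subsection{Action of $\Ac$}
\subsubsection{}\label{wU}
{\bf Lemma.}
{\it Let $w$ be a Whittaker functional on a finite direct sum of Verma modules
of central charge $c$. Then $wU=w\Ac$.}

\begin{proof}
Assign to $L_n$ the degree $n+1$. Let $W_d$ be the span of the functionals
$wL_{n_1}\cdots L_{n_j}$ of total degree at most $d$. A permutation of factors
changes a monomial by monomials which are shorter and have smaller degree. A
monomial of negative degree with nondecreasing indices starts with some $L_n$,
$n\le-2$, and so kills $w$. By induction on the number of factors, $W_d=0$ for
$d<0$.

The operators $L_n$ induce commuting operators $x_n$ of degree $n+1$ on
$\bigoplus_dW_d/W_{d-1}$, and the class of $w$ is a cyclic vector for them. Hence
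$x_{-1}=1$ and $x_n=0$ for $n\le-2$.

Let $f\in W_d$. If the factors with negative indices in a normally ordered
monomial have total degree less than $-d$, then the monomial kills $f$. So only
finitely many monomials in Lemma~\ref{modes}\,(i) contribute to $fI_{2k-1}$. The
degree of each of them equals the number of its factors. Therefore
$W_dI_{2k-1}\subset W_{d+k}$, and the induced operator is
\[
\sum_{n_1+\dots+n_k=0}x_{n_1}\cdots x_{n_k}
=k\,x_{k-1}+(\text{a polynomial in }x_0,\dots,x_{k-2})\,.
\]
These polynomials generate $\C[x_0,x_1,\dots]$. Induction on $d$ gives
$W_d\subset w\Ac$.
\end{proof}

\subsection{Verma modules}
The module $M=M(c,h)$ has a unique Whittaker functional $w$ with $w(v_h)=1$. On
$M[N]$ it is the coefficient of $L_{-1}^Nv_h$.

\subsubsection{}\label{cyc}
{\bf Lemma.}
{\it\begin{enumerate}
\item[(i)] If $v\in M$ and $w(Uv)=0$, then $v=0$.
\item[(ii)] The functional $w$ is nonzero on every eigenvector of $\Ac$ in $M$.
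In particular, two eigenvectors with the same character are proportional.
\item[(iii)] For every $N$, there exist $X_1,\dots,X_d\in\Ac$ such that
$wX_1,\dots,wX_d$ restrict to a basis of $M[N]^*$. For any such choice, the
operators $X_j$ form a basis of the commutant of $\Ac$ in $\End M[N]$.
\end{enumerate}}

\begin{proof}
A nonzero submodule contains a nonzero singular vector, so (i) follows from
Theorem~\ref{sing}. By (i) and Lemma~\ref{wU}, the functionals in $w\Ac$ have no
common kernel. This gives (ii) and the existence of the $X_j$. Let $G$ commute
with $\Ac$ on $M[N]$, and write $wG=\sum_jf_j\,wX_j$. Then $G-\sum_jf_jX_j$
annihilates $w\Ac$ and hence is zero.
\end{proof}

For resonant Verma modules with $c=-2$, uniqueness of the eigenline was obtained
in \cite{Zho} by a different method.

\section{Fock modules and algebra $A_N$}\label{sec fock}

\subsection{Definition}
Let $F=\C[a_{-1},a_{-2},\dots]$, where $a_{-n}$ has level $n$. Let
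$a_n=n\,\partial/\partial a_{-n}$ for $n>0$, and let $a_0$ be a number $p$. The
field $a(u)=\sum_na_ne^{-nu}$ and the homomorphism $\iota_\rho$ make $F$ a
Virasoro module $F_p$, with
\[
L_n=\frac12\sum_{k\in\Z}:\!a_ka_{n-k}\!:-\,\rho\,n\,a_n-\frac{\rho^2}2\,\delta_{n,0}\,.
\]
The vector $1$ is singular of weight $h=(p^2-\rho^2)/2$. For $X\in\Ac$, we
denote by $X(\beta,p)$ its action on $F_p$. The matrix elements of $X(\beta,p)$
are polynomials in $\beta^{\pm1}$ and $p$. Denote by $A_N(\beta,p)$ the image of
$\Ac$ in $\End F[N]$.

Let $\Theta$ be the automorphism of $F$ which changes the signs of all $a_{-n}$.
We equip $F$ with the positive definite Hermitian form for which $\|1\|=1$ and
$a_n^\dag=a_{-n}$, $n\ne0$.

\subsubsection{}\label{herm}
{\bf Lemma.}
{\it We have $\Theta X(\beta,p)\Theta=X(\beta,-p)$ for $X\in\Ac$. If $\beta$ and
$p$ are real, then the operators $I_{2k-1}(\beta,p)$ are Hermitian.}

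\begin{proof}
By Lemma~\ref{Jk}, the action of $\Ac$ does not change if $\rho$ is replaced by
$-\rho$. Conjugation by $\Theta$ replaces $(\rho,p)$ by $(-\rho,-p)$. This gives
the first statement. For real parameters, the adjoint of $L_n$ is $L_{-n}$ with
$\rho$ replaced by $-\rho$, and all matrices are real. The second statement now
follows from Lemma~\ref{modes}\,(ii).
\end{proof}

\subsection{Homomorphism $\pi:M(c,h)\to F_p$}
Let $\pi(\beta,p)$ be the homomorphism sending $v_h$ to $1$. For integers $r,s$,
set
\[
p_{r,s}=\frac s\beta-\frac{r\beta}2\,,\qquad\text{so that}\qquad
\beta p_{r,s}=s-rt\,.
\]

\subsubsection{}\label{det}
{\bf Theorem} \cite{TK}, \cite{FFu}, \cite[Chapter 8]{IK}.
{\it The map $\pi(\beta,p)$ is invertible on level $N$ unless $p=p_{r,s}$ for
some $r,s\ge1$ with $rs\le N$.}

\subsubsection{}\label{mult}
{\bf Corollary.}
{\it For all $\beta,p,\chi$, we have $\dim M(c,h)^\chi=\dim F_p^\chi$.}

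\begin{proof}
For $X\in\Ac$, the characteristic polynomials of $X$ on $M(c,h)[N]$ and on
$F_p[N]$ are equal for generic $p$, and hence for all $p$. Choose $X$ which
separates the characters occurring in these two spaces.
\end{proof}

\subsection{First main theorem}
\subsubsection{}\label{first}
{\bf Theorem.}
{\it Let $\Omega\subset\C^\times\times\C$ be open, and let
$G:\Omega\to\End F[N]$ be a holomorphic function such that $G(\beta,p)$ commutes
with $A_N(\beta,p)$ at every point. Then $G(\beta,p)\in A_N(\beta,p)$ at every
point of $\Omega$.}

\begin{proof}
Fix a point of $\Omega$ and choose $X_1,\dots,X_d$ as in Lemma~\ref{cyc}\,(iii)
at this point. The functionals $wX_j$ form a basis of $M(c,h)[N]^*$ throughout a
small ball $B$ around the point.

By Lemma~\ref{herm}, both $\pi(\beta,p)$ and $\Theta\pi(\beta,-p)$ are
homomorphisms of $\Ac$-modules $M(c,h)[N]\to F_p[N]$. If neither is invertible,
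then $p=p_{r,s}=-p_{r',s'}$ for positive integers $r,s,r',s'\le N$, so that
$t=(s+s')/(r+r')$. Such points form a finite set $Z$.

Near a point of $B\setminus Z$, transport $G$ to $M(c,h)[N]$ by an invertible one
of the two maps. Lemma~\ref{cyc}\,(iii) gives
\begin{equation}\label{expand}
G(\beta,p)=\sum_{j=1}^df_j(\beta,p)\,X_j(\beta,p)
\end{equation}
with holomorphic coefficients. The operators $X_j(\beta,p)$ are linearly
independent there, so the functions $f_j$ are well defined on $B\setminus Z$.
Since $B$ has dimension two, they extend to $B$ by Hartogs' theorem. By
continuity, \eqref{expand} holds on $B$.
\end{proof}

\section{Integrals of vertex operators}\label{sec int}

\subsection{Operators $\Ic(f;p)$}
From now on $|\arg\beta|<\pi/4$, that is, $\operatorname{Re}t>0$. Set
\[
q=e^{\pi it}\,,\qquad \xi=q^2\,,\qquad z=e^{-2\pi i\beta p}\,.
\]
A {\it word\/} is a sequence $\eps=(\eps_1,\dots,\eps_n)$ of signs $\pm1$. Its
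charge is $|\eps|=\sum_j\eps_j$. For real $\theta_1,\dots,\theta_n$, let
\begin{align*}
E_\eps(\theta)&=
\exp\Bigl(\beta\sum_{m>0}\frac{a_{-m}}m\sum_j\eps_je^{im\theta_j}\Bigr)
\exp\Bigl(-\beta\sum_{m>0}\frac{a_m}m\sum_j\eps_je^{-im\theta_j}\Bigr),\\
\Phi_\eps(\theta;p)&=
\prod_{j<l}\Bigl|2\sin\frac{\theta_j-\theta_l}2\Bigr|^{2t\eps_j\eps_l}
\exp\Bigl(i(\beta p+t|\eps|)\sum_j\eps_j\theta_j\Bigr)\,E_\eps(\theta)\,.
\end{align*}
We regard these expressions as collections of blocks $F[N]\to F[N']$. The block
of $E_\eps$ is a homogeneous Laurent polynomial of degree $N'-N$ in the variables
$e^{i\theta_j}$. We have
\begin{equation}\label{ThPhi}
\Theta\,\Phi_\eps(\theta;-p)\,\Theta=\Phi_{-\eps}(\theta;p)\,.
\end{equation}

Let $\Delta_n=\{2\pi>\theta_1>\dots>\theta_n>0\}$. For a function $f$ supported
on words of a fixed length $n$ and a fixed charge, set
\[
\Ic(f;p)=\sum_\eps f(\eps)\int_{\Delta_n}\Phi_\eps(\theta;p)\,d\theta\,.
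\]
For sufficiently small $t>0$ the integrals converge for all $p$. Denote by
$\delta_\eps$ the indicator function of a word $\eps$. Define a product of
functions on words by
\begin{equation}\label{shuffle}
(f*g)(\eps)=\sum_Jf(\eps_J)\,g(\eps_{J^c})
\prod_{j\in J,\ l\notin J}q^{\,\eps_j\eps_l\sgn(l-j)}\,,
\end{equation}
where $J$ runs over the sets of positions of $\eps$ and $\eps_J$ is the
corresponding subword.

\subsubsection{}\label{prod}
{\bf Lemma.}
{\it Let $t>0$ be sufficiently small. Let $g$ have charge $e$, and assume that
$\Ic(g;p)$ changes the level by a fixed number. Then
$\Ic(f;p+e\beta)\,\Ic(g;p)=\Ic(f*g;p)$.}

\begin{proof}
Insert between the two factors the operator equal to $x^N$ on $F[N]$, where
$0<x<1$. Only one intermediate level contributes to a given block, so we recover
the left-hand side as $x\to1$. For $x<1$ the sum over the intermediate levels
converges uniformly in the angles and can be taken inside the integrals. Normal
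ordering of $E_\eps(\theta)$ and $E_{\eps'}(\theta')$ produces the factor
$\prod_{j,l}(1-xe^{i(\theta'_l-\theta_j)})^{2t\eps_j\eps'_l}$. Since
$|1-xe^{i\alpha}|\ge\frac12|1-e^{i\alpha}|$, we may let $x\to1$ by dominated
convergence. For $0<|\alpha|<2\pi$ we have
\[
(1-e^{-i\alpha})^{\pm2t}=
\bigl|2\sin(\alpha/2)\bigr|^{\pm2t}\,q^{\pm\sgn\alpha}\,e^{\mp it\alpha}.
\]
The factors $e^{\mp it\alpha}$ turn the coefficients $\beta p+2te+t|\eps|$ and
$\beta p+te$ in the two exponents into the same number $\beta p+t(|\eps|+e)$. It
remains to split the domain of integration according to the order of all the
angles.
\end{proof}

\subsection{Screening operators}
For $r\ge1$ and $s\in\Z$, set
\[
S_{r,s}=\Ic(\delta_{+^r};p_{r,s})\,,\qquad
\bar S_{r,s}=\Ic(\delta_{-^r};p_{-r,s})\,.
\]
The integrands are the products of
$\prod_{j<l}|e^{i\theta_j}-e^{i\theta_l}|^{2t}$ and
$e^{\pm is\sum\theta_j}E_{\pm^r}(\theta)$. They are symmetric and periodic, so
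each integral equals $1/r!$ times the integral over the torus. Hence $S_{r,s}$
lowers the level by $rs$, and $\bar S_{r,s}$ raises it by $rs$. Both operators
are holomorphic in $\beta$. For $\beta>0$ the formulae give
\begin{equation}\label{adj}
S_{r,s}^\dag=\bar S_{r,s}=\Theta S_{r,-s}\Theta\,.
\end{equation}

\subsubsection{}\label{scr}
{\bf Theorem} \cite{TK}.
{\it The operator $S_{r,s}:F_{p_{r,s}}\to F_{p_{-r,s}}$ is a homomorphism of
Virasoro modules.}

\medskip
Together with Lemma~\ref{herm}, this shows that for $\beta>0$ the operator
$\bar S_{r,s}S_{r,s}$ commutes with $\Ac$ on $F_{p_{r,s}}$.

\subsection{Nonlocal integrals of motion}
For $n\ge1$, set
\[
g_n=\delta_{(-+)^n}+z\,\delta_{(+-)^n}\,,\qquad G_n(\beta,p)=\Ic(g_n;p)\,.
\]
Up to normalization, these are the nonlocal integrals of motion of \cite{BLZ1}.
By \eqref{ThPhi},
\begin{equation}\label{ThG}
\Theta\,G_n(\beta,-p)\,\Theta=z^{-1}G_n(\beta,p)\,.
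\end{equation}

\subsubsection{}\label{cont}
{\bf Lemma.}
{\it The operator $G_n$ preserves the level. On $F[N]$ it equals the diagonal
block of
\begin{equation}\label{Gn}
\frac{2\pi}n\int_{\Delta_{2n-1}}
\Phi_{(-+)^n}(\theta_1,\dots,\theta_{2n-1},0;p)\,d\theta\,.
\end{equation}
It continues to a meromorphic function of $(\beta,p)$, which is holomorphic at
every point where $2mt\notin\Z$ for $m=1,\dots,n$.}

\begin{proof}
Integrate $\Phi_{(-+)^n}$ over the domain
$\theta_{2n}+2\pi>\theta_1>\dots>\theta_{2n}$, $0<\theta_{2n}<2\pi$. Consider the
part where exactly $j$ angles exceed $2\pi$, $0\le j<2n$. Subtraction of $2\pi$
from these angles identifies this part with $\Delta_{2n}$. The integrand becomes
$\Phi_{(-+)^n}$ for even $j$ and $z\Phi_{(+-)^n}$ for odd $j$. So the integral
equals $nG_n$. A shift of all angles by $\alpha$ multiplies the block
$F[N]\to F[N']$ of the integrand by $e^{i(N'-N)\alpha}$. This proves the first
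two statements.

The $2n$ points in \eqref{Gn} cut the circle into $2n$ gaps. Split the domain
according to the order of their lengths, $y_1<\dots<y_{2n}$. On each part use
the coordinates $\tau_k=y_k/y_{k+1}\in(0,1)$, $k=1,\dots,2n-1$. Call a function
a unit if it is positive and real analytic on the closed cube. Then $y_{2n}$ is a
unit, $y_k=\tau_k\cdots\tau_{2n-1}\,y_{2n}$, and the Jacobian is
$\prod_k\tau_k^{k-1}$ times a unit.

For two of the points, take the arc between them which does not contain the
largest gap. Its length is at most $2\pi-\pi/n$. Hence
$|2\sin\frac{\theta_j-\theta_l}2|$ equals, up to a unit, the largest gap in this
arc. It contains the factor $\tau_k$ exactly when the two points are joined by a
chain of gaps from among the $k$ smallest ones. These $k$ gaps divide the points
into clusters of consecutive points. The signs alternate around the circle, so
for each cluster $C$ the sum of $\eps_j\eps_l$ over the pairs in $C$ equals
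$-\lfloor|C|/2\rfloor$. Thus the integrand has the form
\[
\psi(\tau;\beta,p)\prod_k\tau_k^{\,k-1-2m_kt}\,,\qquad
m_k=\sum_C\bigl\lfloor|C|/2\bigr\rfloor\in\{1,\dots,n\}\,,
\]
where $\psi$ is smooth on the closed cube and holomorphic in $\beta,p$.
Integration by parts continues the integral meromorphically, with poles only
where one of the exponents is a negative integer.
\end{proof}

\section{Baxter equation}\label{sec bax}

\subsection{Functions $\qq_n$}
For a word $\eps$ of length $2n$ and charge zero, set
\begin{equation}\label{qn}
\qq_n(\eps)=(1-z)\sum_{m\ge0}z^m\prod_{j:\ \eps_j=-1}
\bigl(1-\xi^{-m-\eps_{j+1}-\dots-\eps_{2n}}\bigr)\,.
\end{equation}
This power series in $z$ sums to a rational function, and $\qq_0=1$. Let
$\kappa=(\xi-1)^2/\xi$. The next lemma is the Baxter equation of \cite{BLZ2},
\cite{BLZ3}. Its proof uses their oscillator representation.

\subsubsection{}\label{TQ}
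{\bf Lemma.}
{\it For $\xi\ne1$ and $n\ge1$, we have}
\[
(\xi^n-1)(1-z\xi^{-n})\,\qq_n=\sum_{k=1}^n\kappa^k\,g_k*\qq_{n-k}\,.
\]

\begin{proof}
Consider nonnegatively graded spaces $X$ with finite-dimensional components,
with the degree operator $H$ and two operators $e_\pm$ of degrees $\pm1$. Set
$\tau_X(\eps)=\tr(z^He_{\eps_1}\cdots e_{\eps_n})$. This function is supported
on words of charge zero and is additive in exact sequences. On $X\otimes Y$ let
$e_\pm$ act as $e_\pm\otimes\xi^{\pm H}+1\otimes e_\pm$. If both subwords in
\eqref{shuffle} have charge zero, then the product of the powers of $q$ there
equals $\prod\xi^{\eps_j\eps_l}$, taken over $j\in J$, $l\notin J$, $j<l$.
Therefore $\tau_{X\otimes Y}=\tau_X*\tau_Y$.

Let $X$ have a basis $x_0,x_1$, and let $Y_\lambda$ have a basis
$y_0,y_1,\dots$, where the index is the degree and
\[
e_+x_0=x_1\,,\quad e_-x_1=\kappa\lambda\,x_0\,,\qquad
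e_+y_m=y_{m+1}\,,\quad e_-y_m=\lambda(1-\xi^{-m})\,y_{m-1}\,.
\]
Then $\tau_X=1+z+\sum_{n\ge1}(\kappa\lambda)^ng_n$ and
$(1-z)\,\tau_{Y_\lambda}=\sum_{n\ge0}\lambda^n\qq_n$. The vectors
\[
u_m=x_0\otimes y_m+\frac{\xi^m-1}{\xi-1}\;x_1\otimes y_{m-1}
\]
satisfy $e_+u_m=u_{m+1}$ and $e_-u_m=\xi\lambda(1-\xi^{-m})\,u_{m-1}$. So they
span a copy of $Y_{\xi\lambda}$ in $X\otimes Y_\lambda$. In the basis
$x_1\otimes y_m$, the quotient is $Y_{\lambda/\xi}$ with the degree shifted by
one. Hence
$\tau_X*\tau_{Y_\lambda}=\tau_{Y_{\xi\lambda}}+z\,\tau_{Y_{\lambda/\xi}}$. Take
the coefficient of $\lambda^n$.
\end{proof}

\subsection{Operators $R_n$}
Define meromorphic functions of $(\beta,p)$ with values in $\End F[N]$ by
$Q_0=1$ and
\begin{equation}\label{Rn}
R_n=\sum_{k=1}^n\kappa^k\,G_k\,Q_{n-k}\,,\qquad
Q_n=\frac{R_n}{(\xi^n-1)(1-z\xi^{-n})}\,.
\end{equation}
Thus $R_n-\kappa^nG_n$ is a polynomial in $G_1,\dots,G_{n-1}$. We say that $t$ is
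{\it $r$-regular\/} if $2mt\notin\Z$ for $m=1,\dots,r$. In that case
$\xi^m\ne1$ for $m=1,\dots,r$.

\subsubsection{}\label{res}
{\bf Lemma.}
{\it Let $t$ be $r$-regular and $s\in\Z$. Then $R_r$ is holomorphic in a
neighborhood of $(\beta,p_{r,s})$, and}
\begin{equation}\label{RSS}
R_r(\beta,p_{r,s})=-(-q)^{-r}(1-\xi^r)^2\;\bar S_{r,s}\,S_{r,s}\,.
\end{equation}

\begin{proof}
At $p=p_{r,s}$ we have $z=\xi^r$. The denominators of $Q_1,\dots,Q_{r-1}$ become
$(\xi^n-1)(1-\xi^{r-n})\ne0$. So $R_r$ is holomorphic by Lemma~\ref{cont}.

Both sides of \eqref{RSS} are meromorphic in $\beta$, so we may assume that
$t>0$ is small. By Lemmas~\ref{prod} and~\ref{TQ} and induction,
$Q_n=\Ic(\qq_n;p)$ for $n<r$. In the same way $R_r=\Ic(f;p)$, where $f$ is the
value of $(\xi^r-1)(1-z\xi^{-r})\,\qq_r$ at $z=\xi^r$.

Expand the product in \eqref{qn}. Only the term containing $\xi^{-rm}$ has a pole
at $z=\xi^r$. Let $\nu(\eps)$ be the number of pairs $j<l$ with $\eps_j=-1$,
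$\eps_l=1$. Then
$\sum_{j:\,\eps_j=-1}\sum_{l>j}\eps_l=\nu(\eps)-\binom r2$, and we obtain
\[
f(\eps)=-(1-\xi^r)^2(-1)^r\,\xi^{\binom r2-\nu(\eps)}.
\]
On the other hand, $(\delta_{-^r}*\delta_{+^r})(\eps)=q^{r^2}\xi^{-\nu(\eps)}$.
Since $p_{-r,s}=p_{r,s}+r\beta$, Lemma~\ref{prod} gives \eqref{RSS}.
\end{proof}

The following property of the nonlocal integrals goes back to \cite{BLZ1},
\cite{BLZ3}. We deduce it from Lemma~\ref{res}.

\subsubsection{}\label{comm}
{\bf Lemma.}
{\it The operators $G_n(\beta,p)$ commute with $\Ac$.}

\begin{proof}
We use induction on $n$. By analytic continuation, we may assume that $t>0$ is
small, and in particular that $2nt<1$. Let $X\in\Ac$ and $x=\beta p$. Let $f(x)$
be a matrix element of $e^{\pi ix}[X(\beta,p),G_n(\beta,p)]$. In \eqref{Gn} we
have $-2\pi\le\sum_j\eps_j\theta_j\le0$. Hence $f$ is entire and
\[
|f(x)|\le C\,(1+|x|)^d\,e^{\pi|\operatorname{Im}x|}
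\]
for some $C,d$.

At $p=p_{n,s}$ the operator $R_n$ commutes with $\Ac$ by \eqref{RSS} and
Section~\ref{scr}. By the induction hypothesis, so does $G_n$. Thus $f$ vanishes
on $\Z-nt$. By \eqref{ThG} and Lemma~\ref{herm}, it also vanishes on $\Z+nt$.
These two sets are disjoint. Therefore
\[
\frac{f(x)}{\sin\pi(x+nt)\,\sin\pi(x-nt)}
\]
is an entire function. It has polynomial growth outside small discs around the
zeros of the denominator, and hence everywhere, by the maximum principle. So it
is a polynomial. It tends to zero along the imaginary axis, and therefore $f=0$.
\end{proof}

\subsection{Second main theorem}
\subsubsection{}\label{second}
{\bf Theorem.}
{\it Let $\beta>0$, and let $t$ be $r$-regular. Then for all $s\in\Z$ and
$N\ge0$, the restriction of $S_{r,s}^\dag S_{r,s}$ to $F[N]$ belongs to
$A_N(\beta,p_{r,s})$.}

\begin{proof}
By Lemmas~\ref{res} and~\ref{comm}, the function $R_r$ satisfies the assumptions
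of Theorem~\ref{first} in a neighborhood of $(\beta,p_{r,s})$. The scalar factor
in \eqref{RSS} is nonzero.
\end{proof}

\section{Minimal models}\label{sec min}

\subsection{Statement of results}
Let $P,P'\ge2$ be coprime, and let $c$ and the Kac table be given by \eqref{kac}.

\subsubsection{}\label{main}
{\bf Theorem.}
{\it The quantum KdV Hamiltonians have real and simple spectrum on
$\bigoplus_hL(c,h)$, where $h$ runs over the distinct numbers of the Kac table.}

\subsubsection{}\label{null}
{\bf Theorem.}
{\it Let $h$ belong to the Kac table. Then a character of $\Ac$ which occurs in
$L(c,h)$ does not occur in the maximal proper submodule of $M(c,h)$.}

\medskip
The proofs are given in Sections~\ref{pf null} and~\ref{pf main}.

\subsection{Felder complex}
At least one of the numbers $P,P'$ is odd. Interchanging them if necessary, we
assume that $P$ {\it is odd}. Set $t=P'/P$ and $\beta=\sqrt{2t}$. Then $t$ is
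$r$-regular for every $r<P$. Formula \eqref{param} gives the central charge
\eqref{kac}, and $(p_{r,s}^2-\rho^2)/2=h_{r,s}$.

Fix $1\le r<P$, $1\le s<P'$, and put $p=p_{r,s}$, $h=h_{r,s}$. We have
$p=p_{r-P,\,s-P'}=-p_{P-r,\,P'-s}$. Consider the homomorphisms
\[
F_{p_{P-r,\,s-P'}}\xrightarrow{\ S'\ }F_p\xrightarrow{\ S\ }F_{p_{-r,s}}\,,
\qquad S'=S_{P-r,\,s-P'}\,,\quad S=S_{r,s}\,.
\]

\subsubsection{}\label{felder}
{\bf Theorem} \cite{F}, see also \cite[Section 4]{TW}.
{\it We have $SS'=0$, and the Virasoro module $\ker S/\im S'$ is isomorphic to
$L(c,h)$.}

\medskip
In \cite{F} the differentials are written as integrals over nested contours.
Moving the contours to the unit circle gives our operators multiplied by nonzero
constants and by factors $(1-\xi^j)/(1-\xi)$ with $1\le j<P$. These factors do
not vanish.

Define the Laplacian
\[
D=S^\dag S+S'S'^\dag\ :\ F_p\to F_p\,.
\]

\subsubsection{}\label{lap}
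{\bf Lemma.}
{\it The restriction of $D$ to $F[N]$ belongs to $A_N(\beta,p)$ for every $N$.
The $\Ac$-module $\ker D$ is isomorphic to $L(c,h)$.}

\begin{proof}
The first summand of $D$ belongs to $A_N(\beta,p)$ by Theorem~\ref{second}. By
\eqref{adj},
\[
S'S'^\dag=\Theta\,S_{P-r,\,P'-s}^\dag\,S_{P-r,\,P'-s}\,\Theta\,.
\]
By Theorem~\ref{second} and Lemma~\ref{herm}, this operator belongs to
$\Theta A_N(\beta,-p)\Theta=A_N(\beta,p)$.

The Hermitian form is positive definite and the levels are finite-dimensional.
Hence $\ker D=\ker S\cap(\im S')^\perp$, and the projection
$\ker D\to\ker S/\im S'$ is bijective. It commutes with $\Ac$.
\end{proof}

\subsection{Proof of Theorem \ref{null}}\label{pf null}
Let $\chi$ occur in $L=L(c,h)$, and let $M=M(c,h)$. The numbers $\beta,p$ are
real. By Lemma~\ref{herm}, the algebra $\Ac$ acts on $F_p^\chi$ by scalars. By
Lemma~\ref{lap}, so does $D$. This scalar is zero, because $\chi$ occurs in
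$\ker D$. Therefore $F_p^\chi=(\ker D)^\chi\cong L^\chi$. By
Corollary~\ref{mult},
\[
\dim M^\chi=\dim F_p^\chi=\dim L^\chi .
\]
Hence the surjection $M^\chi\to L^\chi$ is an isomorphism. \qed

\subsection{Proof of Theorem \ref{main}}\label{pf main}
By Lemmas~\ref{herm} and~\ref{lap}, the Hamiltonians are diagonalizable on
$L(c,h)$ and have real eigenvalues. Let $\chi$ occur in $L(c,h)$. By
Theorem~\ref{null}, $M(c,h)^\chi\cong L(c,h)^\chi$. So $M(c,h)^\chi$ consists of
eigenvectors, and it is one-dimensional by Lemma~\ref{cyc}\,(ii). Thus the
spectrum is simple on each summand.

Suppose that $\chi$ occurs in two summands $L(c,h)$ and $L(c,h')$. Let $w,w'$ be
the Whittaker functionals of the two Verma modules. Choose $v\in M(c,h)^\chi$
and $v'\in M(c,h')^\chi$ with $w(v)=w'(v')=1$. These vectors have nonzero images
in the irreducible quotients, so they generate the Verma modules.

The Whittaker functional $(w,-w')$ on $M(c,h)\oplus M(c,h')$ vanishes on the
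eigenvector $(v,v')$. By Lemma~\ref{wU}, $w(uv)=w'(uv')$ for all $u\in U$. By
Lemma~\ref{cyc}\,(i), the vectors $v$ and $v'$ have the same annihilator in $U$.
Hence $M(c,h)\cong M(c,h')$ and $h=h'$. \qed

\section{Central charges $1$ and $-2$}\label{sec other}

\subsection{Central charge $1$}
\subsubsection{}\label{c=1}
{\bf Theorem.}
{\it The quantum KdV Hamiltonians have real and simple spectrum on
$\bigoplus_{h\ge0}L(1,h)$. For $h\ge0$, a character which occurs in $L(1,h)$ does
not occur in the maximal proper submodule of $M(1,h)$.}

\begin{proof}
Here $\beta=\sqrt2$, $t=1$ and $p=\sqrt{2h}$. It suffices to find an operator $D$
on $F_p$ with the two properties stated in Lemma~\ref{lap}. Then the arguments of
Sections~\ref{pf null} and~\ref{pf main} apply without change.

If $2\sqrt h\notin\Z$, then $M(1,h)$ is irreducible and isomorphic to $F_p$,
see \cite{IK}, and we take $D=0$. Let $h=m^2/4$ with $m\in\Z_{\ge0}$. Then
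$p=p_{1,m+1}$. The operator $S=S_{1,m+1}$ is a nonzero multiple of the raising
operator of $\mathfrak{sl}_2$ in a level one representation of
$\widehat{\mathfrak{sl}}_2$, and $\ker S\cong L(1,m^2/4)$, see \cite{S}. We take
$D=S^\dag S$. We have to show that $D\in A_N(\sqrt2,p)$. Theorem~\ref{second}
does not apply, since $t=1$ is not $1$-regular.

Let $\beta,p$ vary, and let $\gamma(\beta,p)$ be the eigenvalue of $G_1$ on
$F[0]$. By \eqref{Gn}, on $F[N]$ we have
\[
G_1-\gamma=2\pi\int_0^{2\pi}\Bigl(2\sin\frac\theta2\Bigr)^{-2t}
e^{-i\beta p\theta}\,\bigl(E(\theta)-1\bigr)\,d\theta\,,
\]
where $E(\theta)$ is the diagonal block of $E_{-+}(\theta,0)$. Every term of
$E(\theta)-1$ contains a creation operator and an annihilation operator, and each
$a_{\mp k}$ comes with the factor $1-e^{\pm ik\theta}$. So $E(\theta)-1$ vanishes
to the second order at $\theta=0$ and $\theta=2\pi$. Hence $G_1-\gamma$ is
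holomorphic for $0<\operatorname{Re}t<3/2$. It commutes with $\Ac$ by
Lemma~\ref{comm}.

On the curve $p=p_{1,m+1}$, formula \eqref{RSS} gives
$G_1=q\,\bar S_{1,m+1}S_{1,m+1}$ for small $t$. The operator $S_{1,m+1}$ kills
$F[0]$, so $\gamma=0$ there. Thus $G_1-\gamma=q\,\bar S_{1,m+1}S_{1,m+1}$ on the
curve, and this identity continues to $t=1$. Now Theorem~\ref{first}, applied to
$G_1-\gamma$, gives $D\in A_N(\sqrt2,p)$.
\end{proof}

\subsubsection{}
{\bf Corollary.}
{\it The quantum KdV Hamiltonians have simple spectrum on every unitary module
$L(c,h)$ with $c\le1$.}

\begin{proof}
Unitarity implies $h\ge0$. By \cite{FQS}, a unitary module with $c<1$ belongs to
a minimal model with $|P-P'|=1$.
\end{proof}

\subsection{Central charge $-2$}\label{c=-2}
The following example shows that Theorem~\ref{main} does not extend to all
irreducible modules with $c<1$ and real $p$.

Let $\beta=1$, so that $c=-2$. The space $\bigoplus_{p\in\Z}F_p$ is the Fock
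space of a charged free fermion. It has a basis labeled by pairs $(A,B)$ of
finite subsets of $\frac12+\Z_{\ge0}$, with $p=|A|-|B|$. By \cite{DMS} the
Hamiltonians are bilinear in the fermions, see also \cite{MR}, \cite{Zho}. Up to
a nonzero factor and an additive constant, $I_{2k-1}$ acts on a basis vector by
$\sum_{x\in A}x^{2k-1}+\sum_{x\in B}x^{2k-1}$.

Fix a set of $2n$ positive half-integers. Its decompositions into two disjoint
subsets $A,B$ label all basis vectors with a certain character $\chi$. Hence
$\dim F_0^\chi=\binom{2n}n$ and $\dim F_2^\chi=\binom{2n}{n+1}$. By \cite{FFu},
$L(-2,-1/8)=M(-2,-1/8)/M(-2,15/8)$. Corollary~\ref{mult} gives
\[
\dim L(-2,-1/8)^\chi=\binom{2n}n-\binom{2n}{n+1}\,.
\]
This space consists of eigenvectors, since $L(-2,-1/8)$ is a subquotient of
$F_0$. For the set $\{\frac12,\frac32,\frac52,\frac72\}$ we get a
two-dimensional joint eigenspace on level $8$. Here $p=0=p_{2,1}$, and $t=1/2$ is
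not $2$-regular.

\end{document}
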